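\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\dm}{\sqrt{-1}\partial m\wedge\overline{\partial}m}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\PSH}{\mathrm{PSH}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Amp}{\mathrm{Amp}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{$C^{1,1}$ regularity of geodesics in big cohomology classes}
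\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in any big cohomology class the geodesic between the envelopes of two $C^{1,1}$ functions is $C^{1,1}$, jointly in space and time, on the ample locus. The class need not be nef, and the endpoints need not be strictly positive. The same holds for singular endpoints and on compact K\"ahler varieties. The regularity extends to the boundary near every point where the endpoint is $C^{2,1}$ and strictly positive, and an example shows that it can fail elsewhere. The main new ingredient is an interior estimate in the time direction which uses no positivity of the boundary data.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X^n,\omega)$ be a compact K\"ahler manifold, let $A=\{\zeta\in\C\ |\ e^{-1}<|\zeta|<1\}$, and put $t=-\log|\zeta|$. By work of Semmes \cite{Se} and Donaldson \cite{Don}, the Mabuchi geodesic \cite{Mab} from a K\"ahler potential $\vp_0$ to another one $\vp_1$ is described by the Dirichlet problem
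\begin{equation}\label{dirichlet}
\begin{cases}
(\pi^*\omega+\ddbar V)^{n+1}=0 \quad\text{on }X\times A,\\
V|_{t=0}=\vp_0,\quad V|_{t=1}=\vp_1,
\end{cases}
\end{equation}
where $\pi$ is the projection to $X$. Chen \cite{Chen} found a solution with bounded Laplacian, and Chu-Tosatti-Weinkove \cite{CTW1} showed that it lies in $C^{1,1}(X\times\ov A)$. It is not $C^2$ in general \cite{LV,DL}.

If $\omega$ is replaced by a form $\alpha$ whose class is only big, potentials are typically unbounded, and one defines the geodesic as an envelope \cite{DDL}:
\begin{equation}\label{envdef}
V=\sup\{v\in\PSH(X\times A,\pi^*\alpha)\ |\ v^*|_{t=0}\leq\vp_0,\ v^*|_{t=1}\leq\vp_1\}.
\end{equation}
Chu-McCleerey \cite{CM} proved that $V$ is locally $C^{1,1}$ away from the singular set under two hypotheses. The class must be nef, and the endpoints must be strictly positive off the singular set, with a quantitative lower bound. Their theorem covers K\"ahler metrics on singular varieties and K\"ahler currents with analytic singularities.

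These hypotheses exclude the most basic potentials of a big class, namely the envelopes
\[
P_\alpha(f)=\sup\{v\in\PSH(X,\alpha)\ |\ v\leq f\}.
\]
The current $\alpha+\ddbar P_\alpha(f)$ is degenerate off the contact set, and if $[\alpha]$ is not nef it cannot be approximated by K\"ahler forms. The envelope itself is known to be $C^{1,1}$ on the ample locus $\Amp(\alpha)$ when $[\alpha]$ comes from a line bundle \cite{Ber1}, is K\"ahler \cite{To,CZ}, or is nef \cite{CTW2}. In a general big class one has a Laplacian bound, by Berman-Demailly \cite{BD} and Di Nezza-Trapani \cite{DNT}. Nefness has also recently been removed from the regularity theory of the non-degenerate Monge-Amp\`ere equation, by Guyett-Mc Gowan \cite{GM}.

For geodesics with degenerate endpoints, the second order estimates that we know of concern only the spatial directions, even in a K\"ahler class. See He \cite{He}, Berman \cite{Ber2}, \cite{BD} and \cite[Remark 1.3]{CM}, and see \cite{DNR} for the local setting. The reason is that the second time derivative is usually estimated at the boundary, where one divides by the metric of the endpoint.

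Our main technical result, Theorem \ref{main}, dispenses with both hypotheses. Its first consequence is the following.

\begin{theorem}\label{big}
Let $X$ be a compact K\"ahler manifold, $[\alpha]$ a big class, and $f_0,f_1\in C^{1,1}(X)$. Then $P_\alpha(f_0)$ and $P_\alpha(f_1)$ lie in $C^{1,1}_{\loc}(\Amp(\alpha))$, and the geodesic joining them lies in $C^{1,1}_{\loc}(\Amp(\alpha)\times A)$.
\end{theorem}

The next two statements contain Theorems 1.1 and 1.2 and Corollary 4.1 of \cite{CM}, including regularity up to $\partial A$. Exponentially smooth functions, which include those with analytic singularities, are defined in Section \ref{background}.

\begin{theorem}\label{analytic}
Let $X$ be a compact K\"ahler manifold and $[\alpha]$ a big class. Let $\psi,\vp_0,\vp_1\in\PSH(X,\alpha)$ be exponentially smooth, with $\alpha+\ddbar\psi$ a K\"ahler current and $\psi\leq\vp_0,\vp_1$. Suppose that $\vp_0$ and $\vp_1$ have the same singularity type. Then the geodesic joining them lies in $C^{1,1}_{\loc}((X\setminus\Sing(\psi))\times A)$. It is $C^{1,1}$ up to the boundary circle $\{t=i\}$ near every point of $X\setminus\Sing(\psi)$ at which $\alpha+\ddbar\vp_i>0$.
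\end{theorem}

\begin{theorem}\label{variety}
Let $(Y,\omega_Y)$ be a compact K\"ahler variety, and let $\omega_0,\omega_1$ be smooth semipositive forms cohomologous to $\omega_Y$. Then the geodesic joining them lies in $C^{1,1}_{\loc}(Y_{\mathrm{reg}}\times A)$. It is $C^{1,1}$ up to $\{t=i\}$ near every point of $Y_{\mathrm{reg}}$ at which $\omega_i>0$.
\end{theorem}

The estimate in the time direction appears to be new already for \eqref{dirichlet}. There we obtain the best possible power of $t$.

\begin{theorem}\label{kahler}
Let $(X,\omega)$ be a compact K\"ahler manifold and $\vp_0,\vp_1\in\PSH(X,\omega)\cap C^{1,1}(X)$. Then the geodesic $V$ lies in $C^{1,1}_{\loc}(X\times A)$, and
\[
|\nabla^2V_t|\leq C,\qquad 0\leq\partial_t^2V\leq\frac{C}{t(1-t)}.
\]
On $\mathbb P^1$ there are smooth $\omega$-psh endpoints for which the initial velocity $\partial_tV|_{t=0}$ is discontinuous. For these, $\partial_t^2V$ is not bounded by any integrable function of $t$.
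\end{theorem}

\begin{remark}
Theorem 3.1 of \cite{CM} treats the Dirichlet problem on any compact K\"ahler manifold with weakly pseudoconcave boundary. We use the product structure of $X\times A$ and the rotational symmetry of the data, and we make no claim about that more general problem.
\end{remark}

Section \ref{background} fixes notation and collects the standard facts that we need. Theorem \ref{main} is stated and proved in Section \ref{estimates}; the key points are Propositions \ref{transfer} and \ref{key}. In Section \ref{geometry} we deduce the four theorems above and construct the example. Two elementary lemmas are placed in an appendix.

\section{Background and Notation}\label{background}

Until Section \ref{geometry}, $X$ is a compact connected complex manifold with a Hermitian form $\omega$, and $\alpha$ is a smooth closed real $(1,1)$-form. We write $\alpha_v=\alpha+\ddbar v$ and $\Sing(v)=\{v=-\infty\}$. We use the following facts; see \cite[Chapter I, \S5 and \S7]{Dem}.

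\begin{enumerate}[(P1)]
\item If $v$ is psh, $w$ is psh on an open subset $E$, and $\limsup w\leq v$ at each point of $\partial E$, then the function equal to $\max\{v,w\}$ on $E$ and to $v$ elsewhere is psh.
\item A psh function which is bounded above extends across a closed pluripolar set.
\item Let $M(x,\eta)$ be psh, independent of $\operatorname{Im}\eta$ and nondecreasing in $\Re\eta$. If $\phi(x)$ is continuous and psh, then $M(x,\phi(x))$ is psh. (For smooth data, its Levi form on $\xi$ is that of $M$ on $(\xi,2\partial\phi(\xi))$ plus a nonnegative multiple of that of $\phi$ on $\xi$. In general, regularize.)
\item (Kiselman's minimum principle \cite{Kis}.) Let $\mathcal T\subset\C^n\times\C$ be pseudoconvex and invariant under imaginary translations of the last variable $\sigma$, with connected fibers over $\C^n$. If $H$ is psh on $\mathcal T$ and independent of $\operatorname{Im}\sigma$, then $\inf_\sigma H(x,\sigma)$ is psh or identically $-\infty$.
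\end{enumerate}

We call $\psi\in\PSH(X,\alpha)$ a \emph{weight} if $\psi\leq0$, the function $e^\psi$ is continuous, and there are $\delta,N>0$ such that $\alpha_\psi\geq\delta\omega$ and
\begin{equation}\label{slow}
|\psi(y)-\psi(x)|\leq N\quad\text{whenever }\psi(x)>-\infty\text{ and }\dist(x,y)\leq N^{-1}e^{N\psi(x)}.
\end{equation}
Condition \eqref{slow} holds if $\psi$ locally differs by a bounded function from some $\psi_1$ with $e^{C\psi_1}$ Lipschitz. Thus it holds when locally $\psi=c\log\sum|s_j|^2+O(1)$ with $s_j$ holomorphic. It also holds when $\psi$ is \emph{exponentially smooth}, meaning that for every $k$ some $e^{C_k\psi}$, with $C_k>0$, is of class $C^k$ on $X$.

Fix a weight $\psi$ and put $\Omega=X\setminus\Sing(\psi)$. Fix also $\e\in(0,1]$ so small that
\begin{equation}\label{psitilde}
\widetilde\psi:=(1+\e)\psi\quad\text{satisfies}\quad\alpha+\ddbar\widetilde\psi\geq\tfrac\delta2\omega.
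\end{equation}
A function of the form $Ce^{-B\psi}$ with $B,C\geq1$ will be called \emph{moderate}. The letters $K,K_0,K_1$ always denote moderate functions. By \eqref{slow}, for each $K_0$ there is a $K$ such that, for all $x\in\Omega$, the ball of radius $1/K(x)$ about $x$ lies in $\Omega$ and $K_0\leq K(x)$ on it. This will be used without comment.

A function $f\in C^{1,1}_{\loc}(\Omega)$ is \emph{tame} if, for some $C$ and $K$,
\[
\psi-C\leq f\leq C,\qquad|\nabla f|+|\nabla^2f|\leq K\quad\text{a.e. on }\Omega.
\]
Every $f\in C^{1,1}(X)$ is tame. So is every exponentially smooth $f\geq\psi-C$, as one sees by differentiating $f=C_2^{-1}\log e^{C_2f}$ twice.

If $F$ is continuous on $\Omega$ and $\psi-C\leq F\leq C$, we let $P(F)$ be the largest $\alpha$-psh function which is at most $F$ on $\Omega$. A \emph{subgeodesic} is a function $w(x,t)=w_t(x)$ on $X\times(0,1)$ which is $\pi^*\alpha$-psh when viewed on $X\times A$. For tame $\vp_0,\vp_1$ we set
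\begin{equation}\label{Vdef}
V=\sup\{w\text{ a subgeodesic}\ |\ w_t\leq(1-t)\vp_0+t\vp_1\text{ on }\Omega\text{ for all }t\}.
\end{equation}
The upper bound is continuous on $\Omega\times(0,1)$, so $V^*$ is a competitor and $V=V^*$. If $\vp_0=\vp_1=f$, then $V_t=P(f)$. If $\vp_0,\vp_1$ are $\alpha$-psh, then $V$ is the geodesic \eqref{envdef}. Indeed, that envelope is rotation invariant, and its boundary conditions are equivalent to the bound in \eqref{Vdef} by the maximum principle on the annuli $\{x\}\times A$.

For $\tau\in\R$ put
\[
F_\tau=\min\{\vp_0,\vp_1-\tau\},\qquad v_\tau=P(F_\tau).
\]
On $\Omega$ we have the Legendre duality of Darvas-Rubinstein \cite{DR}:
\begin{equation}\label{legendre}
v_\tau=\inf_{0<t<1}(V_t-t\tau),\qquad V_t=\max_{\tau\in\R}(v_\tau+t\tau).
\end{equation}
To see this, note that $v_\tau+t\tau$ competes in \eqref{Vdef}, while the infimum is at most $F_\tau$ and is $\alpha$-psh by (P4). The second formula follows from the first because $V$ is convex in $t$.

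Finally, fix finitely many charts $z_j$, each mapping an open set onto a neighborhood of the closed ball of radius $4$ in $\C^n$, on which $\alpha=\ddbar\rho_j$. Put $U_j^r=\{|z_j|<r\}$, and arrange that the $U_j^1$ cover $X$. For $x\in U_j^3$ and $|\xi|<1$, write $x\pm_j\xi=z_j^{-1}(z_j(x)\pm\xi)$. There is a $\Lambda\geq1$ such that, for $x\in U_j^3\cap U_l^3$ and uniformly small $\xi$, we can find $\xi',\xi''$ of length at most $\Lambda|\xi|$ with
\begin{equation}\label{charts}
x+_j\xi=x+_l\xi',\qquad\dist(x\pm_j\xi,\ x\pm_l\xi'')\leq\Lambda|\xi|^2.
\end{equation}
Here $\xi''$ is the image of $\xi$ under the differential of the transition map.

\section{$C^{1,1}$-Estimates for Big Classes}\label{estimates}

Here is the main technical result. The symbol $\nabla$ refers to derivatives along $X$.

\begin{theorem}\label{main}
Let $\psi$ be a weight, let $\vp_0,\vp_1$ be tame, and define $V$ by \eqref{Vdef}.
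\begin{enumerate}[(a)]
\item There are constants $B,C$ such that, for all $0<t<1$,
\[
|\nabla V_t|+|\nabla^2V_t|\leq Ce^{-B\psi}\quad\text{on }\Omega.
\]
In particular, $P(f)$ is tame whenever $f$ is tame.
\item $V\in C^{1,1}_{\loc}(\Omega\times(0,1))$, and
\[
0\leq\partial_t^2V\leq\frac{Ce^{-B\psi}}{t^2(1-t)^2}.
\]
If $\psi$ is bounded, then $\partial_t^2V\leq C/(t(1-t))$.
\item Suppose that $\vp_0$ is $\alpha$-psh and $\vp_0-\vp_1$ is bounded above. If $\vp_0$ is $C^{2,1}$ near $p\in\Omega$ and $\alpha_{\vp_0}(p)>0$, then $V\in C^{1,1}(U\times[0,\frac12])$ for some neighborhood $U$ of $p$, with $V_0=\vp_0$. The symmetric statement holds at $t=1$.
\end{enumerate}
\end{theorem}

We do not approximate $V$ by solutions of non-degenerate equations, and this is why nefness plays no role. Every estimate is obtained by constructing a competitor for an envelope. We first show that finite difference inequalities pass from an obstacle to its envelope. This gives the spatial estimates, as well as a joint semiconcavity of $v_\tau(x)$ in $(x,\tau)$. We then use the joint inequality to prove that $v_\tau$ is strongly concave in $\tau$, which by \eqref{legendre} is an upper bound for $\partial_t^2V$. A localized form of the same argument gives the boundary estimate.

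Several ideas in the first step come from earlier work. Second differences along holomorphic translations were used by Bedford-Taylor \cite{BT}, and on line bundles by Berman \cite{Ber1,Ber2}. Local suprema over balls are patched with cutoff functions in \cite{Dem92,BK}. Kiselman's principle is combined with a K\"ahler current in \cite{BD,DNT}, following \cite{Dem94}, to bound the Laplacian by means of averages. The use of $\widetilde\psi$ is as in \cite{CTW2,CM}. The time estimate was suggested by Krylov's interior estimates for degenerate Bellman equations \cite{Kry}, although we use none of his results.

After subtracting constants we may assume that $\psi\leq\vp_0,\vp_1\leq0$. Writing $\tau_+=\max\{\tau,0\}$, we then have
\begin{equation}\label{C0}
\psi\leq v_\tau+\tau_+\leq F_\tau+\tau_+\leq0\quad\text{on }\Omega,\text{ for all }\tau\in\R.
\end{equation}
Constants and moderate functions below never depend on $\tau$.

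\begin{proposition}\label{transfer}
Let $k\in\{1,2\}$, and let $F$ be continuous on $\Omega$ with $\psi\leq F+c\leq0$ for some $c\in\R$. Let $\Phi_j(x,\xi)$ be functions on $U_j^3\times\{|\xi|<1\}$ such that $\Phi_j(x,\xi)+\rho_j(x)$ is psh. Suppose there is a $K_0\geq2\Lambda$ such that, for $x\in\Omega\cap U_j^3$ and $|\xi|\leq1/K_0(x)$:
\begin{enumerate}[(i)]
\item $\Phi_j(x,\xi)\leq F(x)+K_0(x)|\xi|^k$;
\item if also $x\in U_l^3$, then $\Phi_j(x,\xi)\leq\Phi_l(x,\xi')+K_0(x)|\xi|^k$ for some $\xi'$ with $|\xi'|\leq\Lambda|\xi|$.
\end{enumerate}
Then there is a $K$, depending only on $K_0$ and the data fixed in Section \ref{background}, such that
\[
\Phi_j(x,\xi)\leq P(F)(x)+K(x)|\xi|^k\quad\text{for }x\in\Omega\cap U_j^3,\ |\xi|\leq1/K(x).
\]
\end{proposition}

\begin{proof}
Adding $c$ to $F$ and to every $\Phi_j$, we may assume that $c=0$. Write $K_0=C_0e^{-B_0\psi}$; we may take $C_0\geq2$. Choose smooth functions $0\leq\chi_j\leq\log(2\Lambda)$ on $U_j^4$, equal to $0$ on $U_j^1$ and to $\log(2\Lambda)$ outside $U_j^2$. Fix $L\geq B_0/\e$ such that $\frac{L\delta}{2}\omega\geq\ddbar\chi_j$ for all $j$.

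Let $0<r\leq1/C_0$. For $x\in\Omega\cap U_j^3$ and $s>\psi(x)$, define
\[
\lambda_j(x,s)=\exp\big(L(\widetilde\psi(x)-s)-\chi_j(x)\big),\qquad
H_j(x,s)=\max_{|\xi|\leq r\lambda_j^2}\Phi_j(x,\xi)+C_0r^k\lambda_j.
\]
Since $\widetilde\psi-s<\e\psi$, we have $\lambda_j\leq e^{B_0\psi}\leq1$. Therefore
\begin{equation}\label{small}
|\xi|\leq r\lambda_j^2\quad\Longrightarrow\quad|\xi|\leq1/K_0\ \text{ and }\ K_0|\xi|^k\leq C_0r^k\lambda_j.
\end{equation}

\medskip\noindent{\bf Step 1.} Plurisubharmonicity in one chart.

\medskip
We claim that, for any local potential $\rho$ of $\alpha$,
\begin{equation}\label{lift}
(x,\sigma)\longmapsto H_j(x,\Re\sigma-\rho(x))+\rho(x)\quad\text{is psh on }\{\Re\sigma>\psi+\rho\}.
\end{equation}
Two potentials differ locally by the real part of a holomorphic function, which can be absorbed into $\sigma$. So we may take $\rho=\rho_j$. With $s=\Re\sigma-\rho_j$, the function
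\[
\log\lambda_j=L(\widetilde\psi+\rho_j)-\chi_j-L\Re\sigma
\]
is psh, by \eqref{psitilde} and the choice of $L$. Hence so is $\lambda_j$. Next,
\[
M(x,\eta)=\max_{|\xi|\leq1}\Phi_j(x,e^\eta\xi)+\rho_j(x),\qquad\Re\eta<0,
\]
is an upper semicontinuous supremum of psh functions, and so is psh. It is independent of $\operatorname{Im}\eta$ and nondecreasing in $\Re\eta$. By (P3), $M(x,\log r+2\log\lambda_j)$ is psh, and \eqref{lift} follows.

\medskip\noindent{\bf Step 2.} Patching the charts.

\medskip
Put $H(x,s)=\max\{H_j(x,s)\ |\ x\in U_j^3\}$. Suppose that $x\in U_j^3\setminus U_j^2$ and $x\in U_l^1$. Then $\lambda_l=2\Lambda\lambda_j$, so $\Lambda r\lambda_j^2\leq r\lambda_l^2$. By (ii) and \eqref{small},
\[
H_j(x,s)\leq\max_{|\xi'|\leq r\lambda_l^2}\Phi_l(x,\xi')+2C_0r^k\lambda_j\leq H_l(x,s).
\]
Near a given $x_0$, therefore, $H$ is the maximum of those $H_j$ for which $x_0\in\ov{U_j^2}$. So $H$ also satisfies \eqref{lift}. It is nonincreasing in $s$, and by (i) and \eqref{small},
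\begin{equation}\label{Hupper}
H(x,s)\leq F(x)+2C_0r^k.
\end{equation}

\medskip\noindent{\bf Step 3.} The competitor.

\medskip
For $x\in\Omega$ define
\[
w(x)=\inf_{s>\psi(x)}\max\{s,H(x,s)\}\geq\psi(x).
\]
Over a coordinate ball in $\Omega$ the domain $\{\Re\sigma>\psi+\rho\}$ is pseudoconvex, and $w+\rho$ is the infimum over $\sigma$ of the maximum of $\Re\sigma$ and the function \eqref{lift}. By (P4), $w$ is $\alpha$-psh on $\Omega$. Taking $s=F(x)+2C_0r^k$ and using \eqref{Hupper}, we get $w\leq F+2C_0r^k$. By (P2), $w$ extends to $X$. Hence
\[
w\leq P(F)+2C_0r^k\quad\text{on }\Omega.
\]

Now fix $x\in\Omega\cap U_j^3$ and let $s=P(F)(x)+3C_0r^k$. Since $s>w(x)$, there is an $s'\in(\psi(x),s)$ with $H(x,s')<s$. By monotonicity, $H(x,s)<s$. Also $s\leq3$ and $\widetilde\psi\geq2\psi$, so
\[
\lambda_j(x,s)^2\geq(2\Lambda)^{-2}e^{-6L}e^{4L\psi(x)}=:1/K_1(x).
\]
We have shown that
\[
\Phi_j(x,\xi)\leq P(F)(x)+3C_0r^k\quad\text{whenever }|\xi|\leq r/K_1(x)\text{ and }0<r\leq1/C_0.
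\]
Take $r=K_1(x)|\xi|$ if $\xi\neq0$, and let $r\to0$ if $\xi=0$. This proves the proposition with $K=3C_0K_1^k$.
\end{proof}

We apply this twice, first to bound the gradient.

\begin{lemma}\label{gradient}
The functions $v_\tau$ are locally Lipschitz on $\Omega$, and $|\nabla v_\tau|\leq K$.
\end{lemma}

\begin{proof}
Take $k=1$, $F=F_\tau$, $c=\tau_+$ and
\[
\Phi_j(x,\xi)=(v_\tau+\rho_j)(x+_j\xi)-\rho_j(x)=v_\tau(x+_j\xi)+O(|\xi|).
\]
Condition (i) holds because $v_\tau\leq F_\tau$ and $\vp_0,\vp_1$ are tame. Condition (ii) follows from the first part of \eqref{charts}. We obtain $v_\tau(x+_j\xi)\leq v_\tau(x)+K(x)|\xi|$ for $|\xi|\leq1/K(x)$. As $K$ is continuous on $\Omega$, we may exchange the two points, and the lemma follows.
\end{proof}

\begin{proposition}\label{semiconcave}
There is a $K$ such that, for all $\tau,h\in\R$, $x\in\Omega\cap U_j^3$ and $|\xi|\leq1/K(x)$,
\begin{equation}\label{joint}
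\tfrac12\big(v_{\tau-h}(x+_j\xi)+v_{\tau+h}(x-_j\xi)\big)\leq v_\tau(x)+K(x)|\xi|^2.
\end{equation}
Moreover, $v_\tau$ and $V_t$ lie in $C^{1,1}_{\loc}(\Omega)$, and their gradients and Hessians are bounded by a moderate function independent of $\tau$ and $t$.
\end{proposition}

\begin{proof}
Take $k=2$, $F=F_\tau$, $c=\tau_+$ and
\[
\Phi_j(x,\xi)=\tfrac12\big((v_{\tau-h}+\rho_j)(x+_j\xi)+(v_{\tau+h}+\rho_j)(x-_j\xi)\big)-\rho_j(x).
\]
This differs from the left side of \eqref{joint} by $O(|\xi|^2)$. That left side is at most each of
\[
\tfrac12\big(\vp_0(x+_j\xi)+\vp_0(x-_j\xi)\big),\qquad\tfrac12\big(\vp_1(x+_j\xi)+\vp_1(x-_j\xi)\big)-\tau,
\]
so (i) follows from tameness. Condition (ii), with the vector $\xi''$, follows from the second part of \eqref{charts} and Lemma \ref{gradient}. Proposition \ref{transfer} now gives \eqref{joint}.

For $V_t$, choose $\tau$ and $h$ so that the maximum in \eqref{legendre} is attained by $\tau-h$ at $x+_j\xi$ and by $\tau+h$ at $x-_j\xi$. Then
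\[
\tfrac12\big(V_t(x+_j\xi)+V_t(x-_j\xi)\big)\leq v_\tau(x)+t\tau+K(x)|\xi|^2\leq V_t(x)+K(x)|\xi|^2.
\]
The gradient bound for $V_t$ follows from Lemma \ref{gradient} and \eqref{legendre}. Since $V_t$ and $v_\tau$ are $\alpha$-psh, Lemma \ref{appA} bounds their Hessians; for $v_\tau$ we use \eqref{joint} with $h=0$.
\end{proof}

We turn to the time direction. For $\tau\in\R$ and $0<h\leq1$ we use the following functions on $\Omega$:
\[
a=v_{\tau-h},\qquad b=v_{\tau+h},\qquad\bar v=\frac{a+b}2,\qquad m=\frac{a-b}{2h},\qquad D=v_\tau-\bar v.
\]
By \eqref{legendre}, $v_\tau$ is concave in $\tau$ with slopes in $[-1,0]$. Hence $0\leq m\leq1$ and $0\leq D\leq h$. One should think of $m$ as the time dual to $\tau$. According to Lemma \ref{appB}, an upper bound for $\partial_t^2V$ follows from a bound $D\geq ch^2$ at those $\tau$ for which $m$ is close to $t$.

\begin{lemma}\label{mlemma}
On $\Omega$ we have
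\begin{equation}\label{room}
\bar v+h\min\{m,1-m\}\leq F_\tau,
\end{equation}
and, for some $K$ independent of $\tau$ and $h$,
\begin{equation}\label{gradm}
h^2\,\dm\leq KD\,\omega.
\end{equation}
\end{lemma}

\begin{proof}
We have $\bar v+hm=a\leq\vp_0$ and $\bar v+h(1-m)=b+h\leq\vp_1-\tau$, which is \eqref{room}. Next, expand $a$ and $b$ to first order in \eqref{joint}, using their Hessian bounds. After enlarging $K$, we get
\[
h\,dm_x(\xi)\leq D(x)+2K(x)|\xi|^2\quad\text{for }|\xi|\leq1/K(x).
\]
If $D(x)=0$, this forces $dm_x=0$. Otherwise take $|\xi|=\sqrt{D(x)}/K(x)$, which is allowed since $D\leq1$. This gives $h|dm_x|\leq3K(x)\sqrt{D(x)}$, and \eqref{gradm} follows on enlarging $K$ again.
\end{proof}

By \eqref{room}, there is room under the obstacle to add a bump function of $m$ to $\bar v$. Doing so costs a multiple of $\dm$ in positivity. By \eqref{gradm}, the cost is small exactly where the desired lower bound for $D$ fails, and there a strictly psh function can pay for it.

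\begin{proposition}\label{key}
Let $t\in(0,1)$ and $\kappa,M,G>0$. Put
\[
t_*=\min\{t,1-t\},\qquad q(y)=1-\frac{(y-t)^2}{t_*^2},\qquad\gamma=\frac{\kappa t_*^2}{2MG},
\]
and let $0<h\leq1$ satisfy $\gamma h^2/G+2\gamma h/t_*\leq1$. Let $W\Subset\Omega$ be an open set on which the function $K$ in \eqref{gradm} is at most $M$. Let $\phi\in C(\ov W)$ satisfy $\alpha_\phi\geq\kappa\omega$ on $W$. Suppose that $\ell:=\bar v-\phi$ satisfies
\[
\ell\geq0\ \text{ on }\ov W,\qquad\ell\geq Gq(m)\ \text{ on }\partial W.
\]
Then $D\geq\gamma h^2(q(m)-\ell/G)$ on $W$. In particular,
\begin{equation}\label{Dlower}
D(x_0)\geq\tfrac12\gamma h^2\quad\text{if }x_0\in W,\ \ell(x_0)\leq G/4\text{ and }|m(x_0)-t|<t_*/2.
\end{equation}
\end{proposition}

\begin{proof}
Define
\[
w=\bar v+\gamma h^2\Big(q(m)-\frac\ell G\Big),\qquad E=\{x\in W\ |\ w(x)>v_\tau(x)\}.
\]
We must show that the open set $E$ is empty. On $\partial W$ we have $w\leq\bar v\leq v_\tau$, so $w=v_\tau$ on $\partial E$. On $E$ we have $0\leq D<\gamma h^2q(m)$. Hence $D<\gamma h^2$ and $q(m)>0$ there, and the latter gives $|q'(m)|\leq2/t_*$.

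Since $m\in C^{1,1}_{\loc}(\Omega)$ and $2h\ddbar m=\alpha_a-\alpha_b$, we have as currents on $E$
\begin{align*}
\alpha_w&=\Big(1-\frac{\gamma h^2}G\Big)\frac{\alpha_a+\alpha_b}2+\gamma hq'(m)\frac{\alpha_a-\alpha_b}2+\frac{\gamma h^2}G\alpha_\phi-\frac{2\gamma h^2}{t_*^2}\dm\\
&\geq\Big(1-\frac{\gamma h^2}G-\frac{2\gamma h}{t_*}\Big)\frac{\alpha_a+\alpha_b}2+\gamma h^2\Big(\frac\kappa G-\frac{2M\gamma}{t_*^2}\Big)\omega\ \geq\ 0.
\end{align*}
Here we used \eqref{gradm}, the bound $D<\gamma h^2$, and the choices of $h$ and $\gamma$.

The parabola $q$ lies below its tangent lines at its zeros $t\pm t_*\in[0,1]$. So $q(y)\leq\frac2{t_*}\min\{y,1-y\}$ on $[0,1]$. As $2\gamma h\leq t_*$ and $\ell\geq0$, \eqref{room} shows that $w\leq F_\tau$.

By (P1), the function equal to $w$ on $E$ and to $v_\tau$ elsewhere is $\alpha$-psh, and it lies below $F_\tau$. It is therefore at most $v_\tau$, and $E$ is empty. For \eqref{Dlower}, note that $q(m(x_0))\geq3/4$.
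\end{proof}

\begin{proposition}\label{interior}
For each $x_0\in\Omega$, the function $t\mapsto V_t(x_0)$ is locally $C^{1,1}$ on $(0,1)$, and its second derivative satisfies the bounds in Theorem \ref{main}(b).
\end{proposition}

\begin{proof}
Fix $t$. We apply Proposition \ref{key} with
\[
G=4(1-2\psi(x_0)),\qquad W=\{\e\psi>-G\},\qquad\phi=\widetilde\psi-\tau_+-1,\qquad\kappa=\delta/2.
\]
Then $x_0\in W\Subset\Omega$. By \eqref{C0}, $\psi-1\leq\bar v+\tau_+\leq0$, so
\[
-\e\psi\leq\ell\leq1-2\psi.
\]
Thus $\ell\geq0$ on $\ov W$, $\ell\geq G\geq Gq(m)$ on $\partial W$, and $\ell(x_0)\leq G/4$. If $K=Ce^{-B\psi}$ in \eqref{gradm}, we may take $M=Ce^{BG/\e}$. Hence $\gamma\geq t_*^2/K_1(x_0)$, for a moderate $K_1$ independent of $x_0$ and $t$. By \eqref{Dlower} and Lemma \ref{appB},
\[
\partial_t^2V(x_0,\cdot)\leq K_1(x_0)/t_*^2\quad\text{on }(t-t_*/2,\ t+t_*/2).
\]
This is the first bound.

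Now suppose that $\psi$ is bounded, so that $\Omega=X$. The case $t=1/2$ of the above gives $c_0,h_0>0$, with $c_0h_0\leq1$, such that $D\geq c_0h^2$ on $\{m=1/2\}$ for all $\tau$ and all $h\leq h_0$. Consider
\[
w=\bar v+c_0h^2\min\{m,1-m\}.
\]
Then $w\leq v_\tau$ on $\{m=1/2\}$, and $w\leq F_\tau$ by \eqref{room}. On each of the open sets $\{m<1/2\}$ and $\{m>1/2\}$, the function $w$ is a constant plus a convex combination of $a$ and $b$, with coefficients $(1\pm c_0h)/2$. So $w$ is $\alpha$-psh on $\{w>v_\tau\}$, and as before this set must be empty. Thus
\[
D\geq c_0h^2\min\{m,1-m\}\quad\text{on }X.
\]
Lemma \ref{appB} gives $\partial_t^2V\leq1/(c_0t_*)$ on $(t-t_*/2,t+t_*/2)$, which is the second bound.
\end{proof}

It remains to estimate $\partial_t^2V$ near the boundary. Step 1 below is a finite difference version of the tangent-normal barrier argument of \cite{CKNS,Guan}. Step 2 adapts the nondegeneracy argument for the obstacle problem \cite{Caf}.

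\begin{proposition}\label{boundary}
Under the hypotheses of Theorem \ref{main}(c), there are a neighborhood $U$ of $p$ and constants $t_0,C>0$ such that $|V_t-\vp_0|\leq Ct$ and $\partial_t^2V\leq C$ on $U\times(0,t_0)$.
\end{proposition}

\begin{proof}
Choose coordinates $z$ centered at $p$, and write $\B_s(x)$ for coordinate balls, $\B_s=\B_s(0)$, and $\beta=\ddbar|z|^2$. Choose $R,\nu\in(0,1]$ such that $\B_{4R}\Subset\Omega$ and, near $\ov{\B}_{4R}$, we have $\alpha=\ddbar\rho$ and
\[
u:=\rho+\vp_0\in C^{2,1},\qquad\ddbar u\geq2\nu\beta.
\]
Put $Y(z,t)=V_t(z)-\vp_0(z)$. If $\vp_0\leq\vp_1+T$, then $\vp_0-Tt$ competes in \eqref{Vdef}, so that $-Tt\leq Y\leq t(\vp_1-\vp_0)$. Using Proposition \ref{semiconcave}, we enlarge $T>0$ so that on $\B_{4R}$:
\begin{itemize}
\item $|\vp_1-\vp_0|\leq T$, and hence $|Y|\leq Tt$;
\item $\vp_1-\vp_0$ and all the $Y(\cdot,t)$ are $T$-Lipschitz;
\item $\ddbar\big(u(z)-u(z+\xi)\big)\geq-T|\xi|\beta$.
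\end{itemize}

\medskip\noindent{\bf Step 1.} The tangent-normal estimate.

\medskip
We claim that, for some $L$,
\begin{equation}\label{tn}
|Y(x,t)-Y(y,t)|\leq Lt|x-y|\quad\text{for }x,y\in\B_R.
\end{equation}
Let $M_1=T/R^2$, $M_2=(T+M_1)/(2\nu)$ and $M_3=T+M_2T$. Fix $x\in\B_R$ and $\xi$ with $|\xi|\leq R$ and $\eta:=M_2|\xi|\leq1$. On $\ov{\B_R(x)}\times(0,1)$ define
\[
w(z,t)=\vp_0(z)+(1-\eta)Y(z+\xi,t)-M_1|\xi||z-x|^2-M_3|\xi|t.
\]
Then $w+\rho$ is the sum of the psh function $(1-\eta)(V+\rho)(z+\xi,t)-M_3|\xi|t$ and of
\[
u(z)-u(z+\xi)+\eta u(z+\xi)-M_1|\xi||z-x|^2.
\]
The complex Hessian of the latter is at least $(2\nu\eta-T|\xi|-M_1|\xi|)\beta=0$. So $w$ is $\pi^*\alpha$-psh. Moreover,
\begin{align*}
(1-\eta)Y(z+\xi,t)&\leq t\big((\vp_1-\vp_0)(z)+T|\xi|+\eta T\big),\\
(1-\eta)Y(z+\xi,t)&\leq Y(z,t)+T|\xi|+\eta Tt.
\end{align*}
The first line gives $w\leq(1-t)\vp_0+t\vp_1$, and the second gives $w\leq V$ where $|z-x|=R$. By (P1) and \eqref{Vdef}, $w\leq V$ on $\B_R(x)\times(0,1)$. At $z=x$ this yields
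\[
Y(x+\xi,t)-Y(x,t)\leq(M_2T+M_3)|\xi|t.
\]
Subdividing the segment from $x$ to $y$, we obtain \eqref{tn}.

\medskip\noindent{\bf Step 2.} Quadratic separation from the obstacle.

\medskip
Put
\[
g_\tau=\vp_0-v_\tau=\sup_{0<t<1}\big(t\tau-Y(\cdot,t)\big)\geq0.
\]
On $\B_R$ this is convex and nondecreasing in $\tau$, vanishes for $\tau\leq-T$, and is at least $\vp_0-\vp_1+\tau$. By \eqref{tn},
\begin{equation}\label{shift}
g_\tau(y)\leq g_{\tau+L|x-y|}(x)\quad\text{for }x,y\in\B_R.
\end{equation}
Let $x\in\B_{R/2}$ and $0<s\leq R/2$. We claim that
\begin{equation}\label{nondeg}
g_\tau(x)>0\quad\Longrightarrow\quad g_{\tau+(L+1)s}(x)\geq\nu s^2.
\end{equation}
Let $y$ maximize $g_\tau(z)-\nu|z-x|^2$ over $\ov{\B_s(x)}$, and let $c>0$ be the maximum. By \eqref{shift}, it is enough to show that $g_{\tau+s}(y)\geq\nu s^2$. This is clear if $|y-x|=s$.

If $|y-x|<s$, then $\vp_0-\nu|z-x|^2-c$ touches $v_\tau$ from below at $y$. Suppose that $v_\tau(y)<F_\tau(y)$. For small $r$, the function
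\[
\vp_0-\nu|z-x|^2-c+\nu\big(r^2/2-|z-y|^2\big)
\]
is then $\alpha$-psh and below $F_\tau$ on $\B_r(y)$, below $v_\tau$ on $\partial\B_r(y)$, and above $v_\tau$ at $y$. By (P1), this contradicts the definition of $v_\tau$. So $v_\tau(y)=F_\tau(y)$. Since $g_\tau(y)>0$, it follows that $v_\tau(y)=\vp_1(y)-\tau$. Therefore
\[
g_{\tau+s}(y)\geq\vp_0(y)-\vp_1(y)+\tau+s=g_\tau(y)+s\geq\nu s^2,
\]
which proves \eqref{nondeg}.

Let $\tau_0$ be the largest zero of $\tau\mapsto g_\tau(x)$. Put $c_1=\nu/(L+1)^2$ and $s_1=(L+1)R/2$. Letting $\tau\downarrow\tau_0$ in \eqref{nondeg}, we get $g_{\tau_0+s}(x)\geq c_1s^2$ for $0\leq s\leq s_1$. Write $g'_\tau$ for the right derivative in $\tau$. For $\tau>\tau_0$, convexity gives
\[
g'_\tau(x)\geq c_1\min\{\tau-\tau_0,s_1\},\qquad g_\tau(x)\leq(\tau-\tau_0)g'_\tau(x).
\]
So $g_\tau(x)\leq g'_\tau(x)^2/c_1$ whenever $g'_\tau(x)<c_1s_1$, and this is trivially true for $\tau\leq\tau_0$. Finally, $g'_{\tau-h}\leq m$ and $\vp_0-\bar v=g_{\tau-h}+hm$. We conclude that
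\begin{equation}\label{quad}
0\leq\vp_0-\bar v\leq m^2/c_1+hm\quad\text{on }\B_{R/2}\cap\{m<c_1s_1\}.
\end{equation}

\medskip\noindent{\bf Step 3.} The normal-normal estimate.

\medskip
Let $C_1=4/c_1+2$, and choose $t_0\in(0,1/2]$ with $2t_0<c_1s_1$ and $4C_1t_0^2\leq\nu R^2/16$. Let $x_0\in U:=\B_{R/4}$ and $0<t\leq t_0$, so that $t_*=t$. Suppose that $h\leq t$ and $|m(x_0)-t|<t/2$. We apply Proposition \ref{key} with
\[
W=\B_{R/4}(x_0)\cap\{m<2t\},\qquad\phi=\vp_0-C_1t^2-\nu|z-x_0|^2,\qquad G=4C_1t^2.
\]
Here $M=\sup_{\B_R}K$, and $\kappa$ is such that $\nu\beta\geq\kappa\omega$ on $\B_R$.

By \eqref{quad}, $0\leq\vp_0-\bar v\leq C_1t^2$ on $\ov W$. Hence $\ell\geq\nu|z-x_0|^2$ on $\ov W$, and $\ell(x_0)\leq G/4$. At a point of $\partial W$, either $m=2t$ and then $q(m)=0$, or $|z-x_0|=R/4$ and then $\ell\geq G$. So the hypotheses hold, and
\[
\gamma=\frac{\kappa}{8MC_1}
\]
does not depend on $t$ or $x_0$. By \eqref{Dlower}, applied for all sufficiently small $h$, and Lemma \ref{appB}, we have $\partial_t^2V(x_0,\cdot)\leq1/\gamma$ on $(t/2,3t/2)$, for every $t\leq t_0$.
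\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (a) is contained in Proposition \ref{semiconcave}; for its last assertion take $\vp_0=\vp_1=f$. The function $V$ is continuous on $\Omega\times(0,1)$, being locally uniformly Lipschitz in $x$ and convex in $t$. Propositions \ref{semiconcave} and \ref{interior} bound its pure second derivatives in space and in time.

For the mixed derivatives, work in a chart and let $\widehat V$ be a mollification of $V+\rho$ in $(z,t)$. It is psh as a function of $z$ and of a complex variable with real part $t$. Hence
\[
|\partial_t\partial_{\ov z_i}\widehat V|^2\leq(\partial_t^2\widehat V)(\partial_{z_i}\partial_{\ov z_i}\widehat V).
\]
Since $\widehat V$ is real, this controls all the mixed derivatives, and (b) follows.

Adding Proposition \ref{boundary}, the same argument bounds all second derivatives of $V$ on $U\times(0,\frac12)$. So $V$ extends to a $C^{1,1}$ function on $U\times[0,\frac12]$, with $V_0=\vp_0$. Replacing $t$ by $1-t$ gives the statement at $t=1$.
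\end{proof}

\section{Geodesics between Singular and Degenerate Metrics}\label{geometry}

To deduce the results of the introduction, we need only choose a weight in each case.

\begin{proof}[Proof of Theorem \ref{big}]
Let $p\in\Amp(\alpha)$. By the definition of the ample locus, there is a K\"ahler current $\alpha_\psi$ such that $\psi\leq0$ is locally of the form $c\log\sum|s_j|^2+O(1)$, is smooth off its poles, and is finite at $p$. Such a $\psi$ is a weight, and $f_0,f_1$ are tame. By Theorem \ref{main}(a), the envelopes $\vp_i=P_\alpha(f_i)$ are tame. By Theorem \ref{main}(b), the geodesic joining them is locally $C^{1,1}$ on $\Omega\times A$, and $p\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
After subtracting a constant, $\psi$ is a weight. The $\vp_i$ are tame, and they are smooth on $\Omega$. Their difference is bounded. Apply Theorem \ref{main}(b) and (c).
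\end{proof}

\begin{proof}[Proof of Theorem \ref{variety}]
We follow the conventions of \cite[Section 2]{CM}. Let $\mu:X\to Y$ be a resolution obtained by blowing up, which is an isomorphism over $Y_{\mathrm{reg}}$ \cite{Hir}, and let $\alpha=\mu^*\omega_Y$. Then $\mu^*\omega_i=\alpha+\ddbar\vp_i$ with $\vp_i\in C^\infty(X)$, and the geodesic is defined by \eqref{envdef} on $X$.

There is an effective divisor $E$, lying over the singular set, such that $-E$ is $\mu$-ample. Let $s_E$ be its defining section. For a suitable Hermitian metric on $\mathcal O(E)$ and small $c>0$, the function $\psi=c\log|s_E|^2\leq0$ is the potential of a K\"ahler current in $[\alpha]$. It is a weight with $\Omega\supset\mu^{-1}(Y_{\mathrm{reg}})$, and the $\vp_i$ are tame. Apply Theorem \ref{main}(b) and (c).
\end{proof}

The example in Theorem \ref{kahler} is modeled on the persistence of sharp corners in Hele-Shaw flow \cite{KLV}.

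\begin{proof}[Proof of Theorem \ref{kahler}]
The estimates are Theorem \ref{main}(a) and (b) with $\alpha=\omega$ and $\psi=0$.

For the example, let $z=x+\sqrt{-1}y$ be an affine coordinate on $\mathbb P^1$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $k=1,2$ put
\[
\Gamma_k=\Big\{0<x<\frac k{100},\ |y|<kx^3\Big\},\qquad
\chi_k(z)=\chi\Big(\frac y{kx^3}\Big)\chi\Big(\frac{100x}k\Big)\quad\text{for }x>0,
\]
and $\chi_k=0$ for $x\leq0$. Then $\chi_k=1$ on $\Gamma_k$, and $\chi_1=0$ outside $\Gamma_2$. Define
\[
f=-\chi_2\,\Re e^{-1/z},\qquad\theta=c\,\chi(|z|)\,e^{-1/(2|z|)}(1-\chi_1)\,dx\wedge dy,
\]
both extended by zero, where $c>0$ is chosen so that $\int\theta=\int\omega$.

Where $\chi_2\neq0$ we have $|\operatorname{Im}(1/z)|\leq4x<\pi/2$ and $\Re(1/z)\geq3/(4x)$. The derivatives of the $\chi_k$ grow only polynomially in $1/|z|$. So $f$ and $\theta$ are smooth on $\mathbb P^1$, and $|\nabla^2f|\leq Ce^{-1/(2|z|)}$. Also $f\leq0$, $f(0)=0$, and $f$ is negative and harmonic on $\Gamma_2$. Since $\chi_1=0$ outside $\Gamma_2$, we have $\theta+c'\ddbar f\geq0$ for small $c'>0$. Solve $\omega+\ddbar\vp_0=\theta$, and put $\vp_1=\vp_0+c'f$. These functions are smooth and $\omega$-psh.

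Let $\dot V_0$ be the decreasing limit of $(V_t-\vp_0)/t$ as $t\downarrow0$. We have $\vp_1\leq V_t\leq\vp_0$, with equality at the origin, so $\dot V_0(0)=0$. Now choose $\tau$ with $c'\inf_{\Gamma_1}f<\tau<0$. As $\theta=0$ on $\Gamma_1$, the function $v_\tau-\vp_0\leq0$ is subharmonic there. It is at most $c'f-\tau$, so it is negative somewhere in $\Gamma_1$. By the maximum principle it is negative on all of $\Gamma_1$.

By \eqref{legendre}, at each point of $\Gamma_1$ there is then a $t$ with $V_t-t\tau<\vp_0$. Hence $\dot V_0<\tau<0$ on $\Gamma_1$. Since $0\in\partial\Gamma_1$, the function $\dot V_0$ is discontinuous at the origin.

If $\partial_t^2V$ were bounded by an integrable function of $t$, the continuous functions $(V_t-\vp_0)/t$ would converge uniformly to $\dot V_0$, which is impossible.
\end{proof}

In particular, the hypothesis $\alpha_{\vp_0}(p)>0$ cannot be dropped from Theorem \ref{main}(c), even for smooth endpoints in a K\"ahler class.

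\appendix

\section{Estimates from Second Differences}

\begin{lemma}\label{appA}
Let $u$ be continuous on an open subset of $\C^n$, and let $M\geq0$. Suppose that $\Delta u\geq-M$ in the sense of distributions, and that
\[
u(x+\xi)+u(x-\xi)-2u(x)\leq M|\xi|^2
\]
for all $\xi$ which are small, locally uniformly in $x$. Then $u\in C^{1,1}_{\loc}$, and the eigenvalues of its real Hessian lie in $[-2nM,M]$.
\end{lemma}

\begin{proof}
Both hypotheses are preserved by mollification. For smooth $u$, each of the $2n$ eigenvalues is at most $M$, and their sum is at least $-M$.
\end{proof}

\begin{lemma}\label{appB}
Fix $x\in\Omega$, an open interval $J\subset(0,1)$, and $c,h_0>0$. In the notation of Section \ref{estimates}, suppose that $D(x)\geq ch^2$ for all $\tau\in\R$ and $0<h\leq h_0$ such that $m(x)\in J$. Then $t\mapsto V_t(x)$ is differentiable on $J$, and its derivative is Lipschitz with constant $1/(2c)$.
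\end{lemma}

\begin{proof}
We suppress $x$. Let $t_1<t_2$ be points of $J$, and let $\tau_1\leq\tau_2$ be any subgradients of the convex function $V$ at $t_1$ and $t_2$. It suffices to show that $2c(\tau_2-\tau_1)\leq t_2-t_1$, and we may assume that $\tau_1<\tau_2$.

By \eqref{legendre}, $-t_i$ is a supergradient of the concave function $\tau\mapsto v_\tau$ at $\tau_i$. So every chord of this function over $[\tau_1,\tau_2]$ has slope in $[-t_2,-t_1]$. That is, $m\in J$ whenever $[\tau-h,\tau+h]\subset[\tau_1,\tau_2]$. By hypothesis, the continuous function $v_\tau+c\tau^2$ then has nonpositive second differences on $[\tau_1,\tau_2]$ for all steps $h\leq h_0$. Hence it is concave there. Comparing its one-sided derivatives at the two ends gives
\[
-t_2+2c\tau_2\leq-t_1+2c\tau_1.\qedhere
\]
\end{proof}

\end{document}
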